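\documentclass[leqno,english]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\O{\mathcal O}
\def\Sy{\mathcal S}
\def\G{\mathcal G}
\def\DD{\mathcal D}
\def\Sc{\mathsf S}
\def\ww{\mathsf w}
\def\d{\partial}
\def\eps{\varepsilon}
\def\si{\sigma}
\def\al{\alpha}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\numberwithin{equation}{section}

\begin{document}
\title[Cantor sets of velocities for NLS]{Cantor sets of asymptotic velocities for the focusing nonlinear Schr\"odinger equation on the line}
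\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the one-dimensional focusing nonlinear Schr\"odinger equation, for any power strictly between cubic and quintic. We construct finite energy solutions whose rescaled density $t|u(t,ty)|^2$ converges to a measure with a singular continuous part. This part is the natural measure of a Cantor set, of dimension arbitrarily close to the value suggested by scaling, and it carries all but an arbitrarily small fraction of the mass. These solutions tend to zero uniformly, and cannot be decomposed into radiation and countably many components with definite velocities, whatever the shape of the components. The proof starts from an explicit solution of the Euler equations with negative pressure. Its modulational instability is overcome by duality, through a weighted estimate for a linear operator of mixed type.
\end{abstract}
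\maketitle

\section{Introduction}

\subsection{Setting}

We study the large time behavior of solutions to
\begin{equation}\label{eq:NLS}
 i\d_tu+\frac12\d_x^2u=-|u|^{2\si}u,\qquad x\in\R,\quad 1<\si<2 .
\end{equation}
The nonlinearity is focusing, short range and mass-subcritical, and $H^1$ solutions are global \cite{Caz}. If the rescaled density $t|u(t,ty)|^2\dd y$ converges narrowly as $t\to\infty$, we call its limit $\mu$ the \emph{asymptotic velocity distribution} of $u$.

For the defocusing equation and data with finite variance, Carles, Chauleur and Ferriere \cite{CCF} prove that the rescaled density depends continuously on $\si$, uniformly in time, and they observe that the focusing dynamics may be different. In their setting, $\mu=|\widehat u_+|^2\dd y$ when $\si>1$, where $u_+$ is the scattering state \cite{TY,BGTV}. For \eqref{eq:NLS}, a resolution into solitons and radiation (see \cite{Tao09}) would give
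\begin{equation}\label{eq:weak-res}
 \mu=|\widehat u_+(y)|^2\dd y+\sum_jM_j\delta_{v_j}.
\end{equation}
Property \eqref{eq:weak-res} is much weaker than soliton resolution. It allows infinitely many components, which may oscillate or spread at any sublinear rate. It only says that the mass which is not radiated travels at countably many velocities. We show that even this fails, for every power in \eqref{eq:NLS}.

Let us recall the closest results. For $\si=1$ the equation is integrable, and soliton resolution holds for generic localized data \cite{BJM}. For nearby powers, asymptotic stability of one soliton is studied in \cite{CM}. In mass-supercritical settings, the non-radiative part is known to consist of finitely many pieces \cite{Tao07}, or to have finitely many velocities \cite{Jia}. In the opposite direction, the rogue waves of infinite order \cite{BLM,BM} are $L^2$ solutions of the cubic equation with anomalously slow decay. They are related to Talanov's solutions of the dispersionless system \cite{Tal,BuJM}, and their spectral data reduce to a singular inner factor generated by a Dirac mass \cite{BLaM}. Soffer \cite{Sof} constructs spreading sub-ballistic solutions in dimension at least two, for a saturated nonlinearity which is mass-critical at small amplitude. In these examples the anomalous behavior is attached to a single velocity.

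\subsection{Main results}

For $0<s<1$, let $E_s\subset[0,1]$ be the self-similar Cantor set with two branches of ratio $2^{-1/s}$. It has dimension $s$. Let $\nu_s$ be its natural probability measure.

\begin{theorem}\label{theo:main}
There exists $\kappa_0>0$ such that the following holds. Let $1<\si<2$ and $s>0$ satisfy
\[
 0<\kappa:=\frac2\si-1-s\le\kappa_0 .
\]
There exist a positive $\varphi\in L^1(\R)$, whose integral can be taken arbitrarily small, and a solution $u\in C(\R;H^1(\R))$ to \eqref{eq:NLS}, such that
\begin{equation}\label{eq:main}
 t|u(t,ty)|^2\dd y\longrightarrow\nu_s+\varphi(y)\dd y\quad\text{narrowly, as }t\to+\infty .
\end{equation}
Moreover $\|u(t)\|_{L^\infty}\to0$ as $t\to+\infty$, and
\begin{equation}\label{eq:decay}
 \int_\tau^{2\tau}\|u(t)\|_{L^\infty}^{2\si}\dd t\lesssim\tau^{\kappa/2},\quad\tau\ge1 .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:main}
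The solution of Theorem~\ref{theo:main} admits no decomposition
\[
 u(t)=u_{\rm rad}(t)+\sum_{j\ge1}u_j(t)+o_{L^2}(1),\quad t\to+\infty,
\]
with the following properties:
\begin{itemize}
\item $t|u_{\rm rad}(t,ty)|^2$ converges in $L^1(\R)$;
\item for each $j$, there is $v_j\in\R$ such that $\|u_j(t)\|_{L^2(|x-v_jt|>ct)}\to0$ for all $c>0$;
\item $\limsup_{t\to\infty}\|\sum_{j>J}u_j(t)\|_{L^2}\to0$ as $J\to\infty$.
\end{itemize}
\end{corollary}

The first condition holds for a free wave, multiplied by any phase correction.

\begin{remark}
The value $2/\si-1$ comes from scaling. An interval of length $\sqrt t$ centered on $tE_s$ carries a mass of order $t^{-s/2}$. There, $|u|^{2\si}$ has size $t^{-\si(1+s)/2}$, which is much larger than $1/t$ exactly when $s<2/\si-1$. This value decreases from $1$ to $0$ as $\si$ goes from the long range threshold to the mass-critical power. Recall also that $u$ scatters if $\|u(t)\|_{L^\infty}^{2\si}$ is integrable in time, by Duhamel's formula. Since $\kappa$ is arbitrarily small, \eqref{eq:decay} shows that this criterion cannot be weakened by any power of $t$.
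\end{remark}

\begin{remark}
The scaling $u\mapsto\lambda^{1/\si}u(\lambda^2t,\lambda x)$, $\lambda\to0$, gives examples which are arbitrarily small in $H^1$. We expect them to be very unstable, and they say nothing about generic data. We do not claim that they have finite variance, nor that $2/\si-1$ bounds the dimension of the singular part of every solution.
\end{remark}

\subsection{Content of the article}

In Section~\ref{sec:euler}, the classical hodograph transform \cite{CF} gives an exact solution of the dispersionless system with velocity distribution $\nu_s+\varphi\,\dd y$. The role of $\varphi$ is to fill the gaps of $E_s$, so that there is no vacuum. In Section~\ref{sec:wkb}, we turn it into an approximate solution of \eqref{eq:NLS}.

Around this solution, Gr\"onwall's lemma loses a factor $\exp(t^c)$, $c>0$, which reflects modulational instability. This is the reason why WKB analysis for focusing equations is usually done in analytic classes \cite{Ger}. Instead, we solve the linearized equation by duality in Section~\ref{sec:low}, prescribing no initial or final value. The use of a first order multiplier and duality for equations of mixed type goes back to Friedrichs \cite{Fri}. The derivatives lost in this step are recovered in Section~\ref{sec:high} by a normal form, in the spirit of \cite{Sha}. The proofs are completed in Section~\ref{sec:end}.

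\smallbreak
Throughout, $\al=2/\si\in(1,2)$ and $E=E_s$, so that $1+\al-s=2+\kappa$. After $\kappa$, we choose a small $\eps>0$, and finally a large time $T_0$, which is increased finitely many times. Implicit constants may depend on $\si,\kappa,\eps$ and $\varphi$.

\section{Preliminary analysis of the dispersionless system}\label{sec:euler}

\subsection{An explicit solution}

Let $0<\eps<1-s$. Using a regularized distance to $E$, pick $\varphi>0$, smooth on $\R\setminus E$ and with a small integral, such that
\begin{gather*}
 \varphi(w)\approx\dist(w,E)^{s-1+\eps}\ \text{ if }|w|\le10,\qquad \varphi(w)\approx w^{-4}\ \text{ if }|w|\ge10,\\
 |\varphi^{(j)}(w)|\lesssim\varphi(w)\min(1,\dist(w,E))^{-j}.
\end{gather*}
Set $\mu=\nu_s+\varphi\,\dd w$. Summing over the gaps of $E$, we find
\begin{equation}\label{eq:frostman}
 \mu(B(w,r))\lesssim r^s\ \ (w\in\R,\ r>0),\qquad \mu(B(w,r))\gtrsim r^s\ \ (w\in E,\ r\le1).
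\end{equation}
We want to solve
\begin{equation}\label{eq:euler}
 \d_t\rho_0+\d_x(\rho_0w)=0,\qquad \d_tw+w\d_xw=\d_x\rho_0^\si .
\end{equation}
Write $\rho_0^\si=z^2/(2\al)$, $c=z/\al$ and $D_0=\d_t+w\d_x$. Then $\rho_0$ is a multiple of $z^\al$, $c^2=\si\rho_0^\si$, and \eqref{eq:euler} reads $D_0z=-c\d_xw$, $D_0w=c\d_xz$. For $(w,z)\in\R\times(0,\infty)$, define
\[
 T=c_*\int\frac{\dd\mu(\xi)}{((w-\xi)^2+z^2)^{\frac{1+\al}2}},\qquad
 X=wT+\frac{c_*}\al\int\frac{(w-\xi)\,\dd\mu(\xi)}{((w-\xi)^2+z^2)^{\frac{1+\al}2}},
\]
where $c_*>0$ is fixed below. Differentiation gives
\begin{equation}\label{eq:hodo}
 X_w=wT_w-cT_z,\qquad X_z=wT_z+cT_w,\qquad \Delta_\al T=0,
\end{equation}
where $\Delta_\al=\d_w^2+\d_z^2+\frac{1+\al}z\d_z$. The function $T$ decreases from $\infty$ to $0$ in $z$, with $T_z<0$. On each level set of $T$, $X$ is an increasing function of $w$ by \eqref{eq:hodo}, and $X-wT$ is bounded by H\"older's inequality. Hence $(w,z)\mapsto(t,x)=(T,X)$ is a diffeomorphism onto $(0,\infty)\times\R$. We use both systems of coordinates. With $\nabla=(\d_w,\d_z)$,
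\begin{equation}\label{eq:fields}
 D_0=\frac{T_w\d_w+T_z\d_z}{|\nabla T|^2},\quad
 c\d_x=\frac{T_w\d_z-T_z\d_w}{|\nabla T|^2},\quad
 \dd x\dd t=c|\nabla T|^2\dd w\dd z .
\end{equation}
In particular \eqref{eq:euler} holds, and there is $S_0$ with $\d_xS_0=w$, $\d_tS_0=\rho_0^\si-w^2/2$.

\subsection{Estimates}

Let $\Omega=\{t\ge T_0\}$. In this region $z\le1$. Set
\[
 \ell=\min(1,z+\dist(w,E)),\qquad \theta=\frac1{t\ell^{2+\kappa}},\qquad
 \DD^I=\ell^i\d_w^i(z\d_z)^j\ \text{ for }I=(i,j).
\]
The solution varies at the scale $\ell$ in velocity, and it is almost a free flow where $\theta$ is small.

\begin{lemma}\label{lem:euler}
For $T_0$ large, the following holds in $\Omega$.
\begin{enumerate}
\item $\ell^{-2-\kappa}\lesssim t\lesssim z^{-2-\kappa}$, and $|\DD^IT|\lesssim T$.
\item There is $\theta_0>0$ such that $z|\nabla T|\gtrsim T$ and $|\DD^I(t\d_xw-1)|\lesssim\theta$ where $\theta\le\theta_0$.
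\item $z|\nabla T|\gtrsim\ell^\eps T$ and $t\d_xw\ge\al/(1+\al)$. Given $\theta_1>0$, we have $z\gtrsim\ell^{1+\eps}$ where $\theta\ge\theta_1$.
\item $|x/t-w|\lesssim t^{(\kappa-1)/2}$ and $t\rho_0\gtrsim\<w\>^{-4}$. If $\dist(w,E)\ge1/2$, then $t\rho_0\lesssim\<w\>^{-4}$.
\item For a suitable $c_*$, $t\rho_0(t,ty)\dd y\to\mu$ narrowly as $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two bounds on $t=T$ follow from \eqref{eq:frostman}. If $z\ge\dist(w,E)$, then $\ell\approx z$, $\theta\approx1$, and $|\DD^IT|\lesssim T$ by differentiating the kernel. If $z\le\dist(w,E)$, we claim that
\begin{equation}\label{eq:Texp}
 T=c'z^{-\al}\varphi(w)+T_1,\qquad|\DD^IT_1|\lesssim\ell^{-2-\kappa}=\theta T,
\end{equation}
with $c'>0$. Split $\mu$ by a smooth cutoff at distance $\ell/4$ from the point under consideration. The far part satisfies the bound on $T_1$, by \eqref{eq:frostman}. The near part has a smooth density $\varphi_1$, and contributes $c'z^{-\al}\varphi_1(w)$ plus
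\[
 \frac{c_*}2\int\frac{\varphi_1(w+\xi)+\varphi_1(w-\xi)-2\varphi_1(w)}{(\xi^2+z^2)^{(1+\al)/2}}\dd\xi .
\]
Since $\al<2$, this integral and its $\DD^I$ derivatives are $\lesssim\varphi\ell^{-\al}\lesssim\ell^{-2-\kappa}$. This proves \eqref{eq:Texp} and (1).

Let $a=-zT_z/T$ and $b=zT_w/T$, so that $t\d_xw=\al a/(a^2+b^2)$. For small $\theta$, \eqref{eq:Texp} gives $T\approx z^{-\al}\varphi$, hence $(z/\ell)^\al\lesssim\theta$. It also shows that $a-\al$ and $b^2$ are $\lesssim\theta+(z/\ell)^2\lesssim\theta$, together with their $\DD^I$ derivatives. This is (2).

The Cauchy--Schwarz inequality in the integrals defining $\nabla T$ gives $a^2+b^2\le(1+\al)a$, hence the lower bound on $t\d_xw$. Where $\theta\ge\theta_1$, $\ell$ is small, and
\[
 \ell^{-2-\kappa}\gtrsim T\gtrsim-zT_z\gtrsim z^{-1-\al}\mu(B(w,z))\gtrsim z^{-\al}\ell^{s-1+\eps}=(\ell/z)^\al\ell^{-2-\kappa+\eps}.
\]
Together with (2), this yields (3).

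To estimate $X-wT$, split the integral at $|w-\xi|=t^{-1/2}$. The two parts are $\lesssim t^{1/2}$ and $\lesssim t^{(\al-s)/2}=t^{(1+\kappa)/2}$. Next, $t\rho_0\approx z^\al T\gtrsim z^{-1}\mu(B(w,z))$, and the last bound in (4) follows from \eqref{eq:Texp}.

Finally, the mass $m_0=\int_{-\infty}^x\rho_0$ satisfies $\d_wm_0=-\rho_0cT_z$ and $\d_zm_0=\rho_0cT_w$. Therefore $m_0=\int F((w-\xi)/z)\dd\mu(\xi)$, where $F(-\infty)=0$ and $F'(\xi)$ is a multiple of $c_*\<\xi\>^{-3-\al}$. Choose $c_*$ such that $F(+\infty)=1$. If $x=ty$ and $t\to\infty$, then $(w,z)\to(y,0)$. As $\mu$ has no atom, $m_0\to\mu((-\infty,y])$, hence (5).
\end{proof}

\subsection{The linearized operator}

We have the identity
\begin{equation}\label{eq:lin-euler}
 (D_0+\d_xw)\frac{D_0\eta}{\rho_0}+\d_x\frac{c^2\d_x\eta}{\rho_0}=\frac1{|\nabla T|^2}\Delta_\al\frac\eta{\rho_0}.
\end{equation}
Indeed, the left hand side is associated with the Dirichlet form
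\[
 \int\frac{(D_0\eta)^2+c^2(\d_x\eta)^2}{\rho_0}\dd x\dd t=\int\frac c{\rho_0}|\nabla\eta|^2\dd w\dd z,
\]
and $\diver(z^{1-\al}\nabla(z^\al\xi))=z\Delta_\al\xi$.

The operator $\Delta_\al$ is the axisymmetric Laplacian in dimension $3+\al$. A right inverse of $-\Delta_\al$ is given by (see \cite{Wei})
\[
 \G F(w,z)=c_\al\iint\!\int_0^\pi\frac{\sin^\al\!\phi\ \dd\phi}{\mathsf R^{1+\al}}\,F(w',z')\,z'^{\,1+\al}\dd w'\dd z',
\]
where $c_\al>0$ and $\mathsf R^2=(w-w')^2+(z-z'\cos\phi)^2+z'^2\sin^2\phi$. We use two properties of this positive symmetric kernel. First, $\mathsf R$ is $1$-Lipschitz in $(w,z)$ and is at least the distance from $(w,z)$ to $(w',z')$, and each derivative of $\mathsf R^{-1-\al}$ in $(w,z)$ costs at most a factor $C/\mathsf R$. Second,
\begin{equation}\label{eq:barrier}
 \Psi\ge0,\quad-\Delta_\al\Psi\ge0\quad\Longrightarrow\quad\G(-\Delta_\al\Psi)\le\Psi .
\end{equation}
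To see this, truncate the source to a compact set, and apply the maximum principle after adding to $\Psi$ a small multiple of the solution $1+z^{-\al}$.

\section{An approximate solution}\label{sec:wkb}

We write $F\in\Sy^{k,n}$ if $|\DD^IF|\lesssim t^{-k}\ell^{-n-C_I\eps}$ in $\Omega$ for all $I$, with exponents $C_I$ independent of $\eps$. Only finitely many functions and derivatives are used, their number depending on $\kappa$. Since $\ell\gtrsim t^{-1/2}$, we can choose $\eps$ so small that all the losses $\ell^{-C\eps}$ below are $\lesssim t^{\kappa/100}$. They are to be compared with the gain
\begin{equation}\label{eq:gain}
 \frac1{t\ell^2}\lesssim t^{-\kappa/3}.
\end{equation}
Indices add under multiplication. Lemma~\ref{lem:euler} and \eqref{eq:fields} give
\begin{equation}\label{eq:calculus}
\begin{gathered}
 D_0:\Sy^{k,n}\to\Sy^{k+1,n},\quad\d_x:\Sy^{k,n}\to\Sy^{k+1,n+1},\quad\Sy^{k+1,n+2+\kappa}\subset\Sy^{k,n},\\
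 \d_xw\in\Sy^{1,0},\qquad\d_x\ln\rho_0\in\Sy^{1,1},\qquad\rho_0^\si\in\Sy^{0,-2}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:solve}
Let $1+\kappa<n\le2$, $n'=n-1-\kappa$, $A\in\Sy^{2,n+1}$ and $B\in\Sy^{2,n}$. Up to increasing $T_0$, there exist $\eta$ and $\psi$ with $\eta/\rho_0\in\Sy^{0,n'}$, $\d_x\psi\in\Sy^{1,n'}$, and
\[
 \d_x\psi+\frac{D_0\eta}{\rho_0}=-A,\qquad D_0\psi-\frac{c^2\d_x\eta}{\rho_0}=-B .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:lin-euler}, these two equations for $\psi$ are compatible if $\xi=\eta/\rho_0$ solves
\[
 \Delta_\al\xi=G:=|\nabla T|^2\big(\d_xB-(D_0+\d_xw)A\big).
\]
Multiply $G$ by a cutoff in $T/T_0$, so that it is supported in $\Omega$, and set $\xi=-\G G$. We omit the factors $\ell^{-C\eps}$, which only shift the exponents by $C\eps$. We have
\[
 |\d_w^iG|\lesssim\ell^{-n-1-i}|\nabla T|^2T^{-3},\qquad\text{and in particular}\quad|G|\lesssim z^{-2-n'}.
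\]
As $-\Delta_\al z^{-n'}=n'(\al-n')z^{-2-n'}$ and $0<n'<1$, \eqref{eq:barrier} gives $\G|G|\lesssim z^{-n'}$.

Fix $(w,z)\in\Omega$, and split $G=G_{\rm near}+G_{\rm far}$ by a smooth cutoff at distance $\ell/8$ from this point. On the support of $G_{\rm far}$, $\mathsf R\gtrsim\ell$, so
\[
 |\d_w^i\G G_{\rm far}(w,z)|\lesssim\ell^{-i}\,\G|G|(w,\ell)\lesssim\ell^{-n'-i}.
\]
On the support of $G_{\rm near}$, $T\ge t_1$ for some $t_1\approx\ell^{-2-\kappa}$. The function $\Psi=\int_{t_1}^\infty\min(T,\tau)\tau^{-3}\dd\tau$ satisfies $\Psi\le1/t_1$ and $-\Delta_\al\Psi=|\nabla T|^2T^{-3}\mathbf 1_{T>t_1}$. Since $\d_w$ commutes with $\G$, \eqref{eq:barrier} gives
\[
 |\d_w^i\G G_{\rm near}|\lesssim\ell^{-n-1-i}/t_1\lesssim\ell^{-n'-i}.
\]
Thus $|\d_w^i\xi|\lesssim\ell^{-n'-i}$. The derivatives $z\d_z$ are estimated inductively from the equation $(z\d_z)^2\xi+\al z\d_z\xi=z^2(G-\d_w^2\xi)$ on $[z/2,z]$. Finally, $\d_x\psi=-A-D_0\xi+\xi\d_xw\in\Sy^{1,n'}$.
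\end{proof}

Let $U=\sqrt\rho\,e^{iS}$, with $\rho=\rho_0+\d_x\eta$ and $S=S_0+\psi$. Define
\[
 A=\frac{\rho\d_x\psi+D_0\eta}{\rho_0},\qquad
 B=D_0\psi+\frac12(\d_x\psi)^2-(\rho^\si-\rho_0^\si)-\frac{\d_x^2\sqrt\rho}{2\sqrt\rho}.
\]
Then
\begin{gather}
 i\d_tU+\frac12\d_x^2U+|U|^{2\si}U=WU,\qquad W=-B+\frac i{2\rho}\d_x(\rho_0A),\notag\\
 \d_t\rho+\d_x(\rho\ww)=0,\qquad\ww:=\d_xS-\rho_0A/\rho .\label{eq:cont}
\end{gather}
Suppose that, for some $n\in(1+\kappa,2]$,
\begin{equation}\label{eq:induction}
 \rho/\rho_0-1\in\Sy^{1,2-\kappa},\quad\d_x\psi\in\Sy^{1,1-\kappa},\quad A\in\Sy^{2,n+1},\quad B\in\Sy^{2,n}.
\end{equation}
This holds with $n=2$ for $\eta=\psi=0$. Add to $(\eta,\psi)$ the correction given by Lemma~\ref{lem:solve}. The increments of $\rho/\rho_0$ and $\d_x\psi$ belong to $\Sy^{1,n'+1}$ and $\Sy^{1,n'}$. So the first two conditions persist, and $\rho/\rho_0\to1$ uniformly by \eqref{eq:gain}.

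The new $A$ consists of products involving at least one increment, and belongs to $\Sy^{2,n'+2-\kappa}$. In the new $B$, the quadratic terms coming from $(\d_x\psi)^2$ and $\rho^\si$ belong to $\Sy^{2,n'+1-\kappa}$. The increment of the last term of $B$ belongs to $\Sy^{3,n'+3}\subset\Sy^{2,n'+1-\kappa}$. Thus \eqref{eq:induction} holds with $n-2\kappa$ instead of $n$. After finitely many steps $n\le1+\kappa$, and we fix the resulting $U$. It satisfies
\begin{equation}\label{eq:U}
 \rho/\rho_0-1\in\Sy^{1,2},\quad\ww-w\in\Sy^{1,1},\quad\ww-\d_xS\in\Sy^{1,0},\quad W\in\Sy^{2,1+\kappa}.
\end{equation}

We now change variables, $u(t,x)=t^{-1/2}e^{ix^2/(2t)}v(t,y)$ with $y=x/t$. Equation~\eqref{eq:NLS} becomes
\begin{equation}\label{eq:v}
 \Sc v+t^{-\si}|v|^{2\si}v=0,\qquad\Sc=i\d_t+\frac1{2t^2}\d_y^2 .
\end{equation}
The operator $-i\d_x$ becomes $\Gamma=y-it^{-1}\d_y$, which commutes with $\Sc$. We set $\|v\|_{H_\Gamma}=\|v\|_{L^2}+\|\Gamma v\|_{L^2}\approx\|u\|_{H^1}$. Let $V$ correspond to $U$, and
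\begin{gather*}
 \varrho=|V|^2=t\rho,\qquad\omega=\rho^\si,\qquad\beta=(\ww-y)/t,\qquad\beta'=(\d_xS-y)/t,\\
 \d=t^{-1/2}\d_y,\qquad\d_0=t\d_t\ \text{ (at fixed }y).
\end{gather*}
We say that $F$ has \emph{order} $k$ if $|\d_0^i\d^jF|\lesssim t^{k+C\kappa}$ for $i+j\le100$. Here and below, the constant $C$ in such exponents is absolute, and $\kappa_0$ is small compared with $1/C$.

\begin{proposition}\label{prop:V}
We have $\Sc V+\omega V=WV$, and:
\begin{itemize}
\item $\d V/V$ and $\d_0V/V$ have order $0$, $\<y\>\omega$ has order $-1$, $W$ and $\beta$ have order $-3/2$, and $\beta-\beta'$ has order $-2$;
\item $\varrho\gtrsim\<y\>^{-4}$, $\varrho\lesssim\<y\>^{-4}$ for $|y|\ge2$, and $\varrho(t)\dd y\to\mu$ narrowly.
\end{itemize}
\end{proposition}

\begin{proof}
We use $\ell^{-1}\lesssim t^{1/2}$ and $z\lesssim t^{(\kappa-1)/2}$. We have $\d=t^{1/2}\d_x$ and $\d_0=tD_0+t^{1/2}(y-w)\d$. The coefficient $t^{1/2}(y-w)$ has order $0$, by Lemma~\ref{lem:euler} and $D_0w=c\d_xz$. The claims then follow from \eqref{eq:calculus}, \eqref{eq:U} and Lemma~\ref{lem:euler}. For the phase of $V$, note that $\IM(\d V/V)=t^{3/2}\beta'$, and that $\d_0V/V$ is given by the equation.
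\end{proof}

\section{The linearized equation: low frequencies}\label{sec:low}

Let $D=\d_t+\ww\d_x$, $\d_m=\rho^{-1}\d_x$ and $r=\d_x\ww$. By \eqref{eq:cont}, $D\rho=-r\rho$, and $D$ and $\d_m$ commute and are skew-symmetric for the measure $\rho\,\dd x\dd t=\varrho\,\dd y\dd t$. In the variables $(t,y)$, $D=\d_t+\beta\d_y$. Let $\Lambda=\d_m\rho^2\d_m=t^{-2}\varrho^{-1}\d_y\varrho\d_y$. For $\tilde V=Ve^\zeta$ we compute
\begin{equation}\label{eq:exp}
 \Sc\tilde V+t^{-\si}|\tilde V|^{2\si}\tilde V=\tilde V\big(W+\mathcal L'\zeta+Q(\zeta)\big),
\end{equation}
where
\begin{gather*}
 \mathcal L'=\mathcal L+i(\beta'-\beta)\d_y,\qquad\mathcal L\zeta=iD\zeta+\tfrac12\Lambda\zeta+2\si\omega\RE\zeta,\\
 Q(\zeta)=\frac{(\d\zeta)^2}{2t}+\omega\big(e^{2\si\RE\zeta}-1-2\si\RE\zeta\big).
\end{gather*}
Let $F$ be real, and suppose that $\eta$ solves $P\eta=\d_mF$, where
\[
 P\eta=P_0\eta+\tfrac14\d_m^2(\rho^2\d_m^2\eta),\qquad P_0\eta=D(\rho^{-2}D\eta)+\si\d_m(\omega\d_m\eta).
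\]
Then the equations
\begin{equation}\label{eq:ab}
 a=\tfrac12\d_m\eta,\qquad\d_mb=-\rho^{-2}D\eta,\qquad Db=\tfrac12\Lambda a+2\si\omega a-F
\end{equation}
are compatible, and $\mathcal L(a+ib)=F$. The symmetric operator $P$ is elliptic at low frequencies and dispersive at high frequencies.

\subsection{An a priori estimate}

In this subsection, $\|\cdot\|$ is the norm of $L^2(\Omega;\rho\,\dd x\dd t)$, and $\gamma=1/8$.

\begin{proposition}\label{prop:apriori}
For $T_0$ large and all real $\eta\in C_c^\infty(\{t>T_0\})$,
\[
 Z:=\Big\|t^{\frac{\gamma-3}2}\frac\eta\rho\Big\|+\Big\|t^{\frac{\gamma-1}2}\frac{D\eta}\rho\Big\|+\big\|t^{\frac{\gamma-2}2}\d_m\eta\big\|+\big\|t^{\frac{\gamma-1}2}\rho\d_m^2\eta\big\|
 \lesssim\big\|t^{\frac{\gamma+\kappa+1}2}\rho P\eta\big\|,
\]
with a constant which remains valid when $T_0$ increases.
\end{proposition}

\begin{proof}
By integration by parts, the third term of $Z$ is bounded by the geometric mean of the first and the fourth. We write $o(1)$ for quantities tending to zero as $T_0\to\infty$, and set $\gamma'=\gamma+\kappa/10$ and $Z_P=\|t^{(\gamma'+1)/2}\rho P\eta\|$.

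\smallbreak
\emph{Step 1: a multiplier.} Since $\si<2$, we can pick $\vartheta\in(\si/2,1)$. Let $\mathsf k=\vartheta r-\gamma/(2t)$. Using $D\rho=-r\rho$ and $D\omega=-\si r\omega$, and integrating with respect to $\rho\,\dd x\dd t$, we obtain
\begin{align*}
 \int t^\gamma(D\eta-\mathsf k\eta)P\eta
 &=\int t^\gamma\Big((1+\vartheta)r-\frac\gamma t\Big)\frac{(D\eta)^2}{\rho^2}+\frac{1-\vartheta}4\int t^\gamma r\rho^2(\d_m^2\eta)^2\\
 &\quad+\si\Big(\vartheta-\frac\si2\Big)\int t^\gamma r\omega(\d_m\eta)^2-\frac12\int P_0(t^\gamma\mathsf k)\eta^2\\
 &\quad-\frac14\int t^\gamma\rho^2\d_m^2\eta\,\big(2\d_m\mathsf k\,\d_m\eta+\eta\,\d_m^2\mathsf k\big).
\end{align*}
By Lemma~\ref{lem:euler}~(3) and \eqref{eq:U}, $tr\ge1/2$. So the first three terms are nonnegative, and they control the squares of the second and fourth terms of $Z$. As $\mathsf k\in\Sy^{1,0}$, \eqref{eq:gain} gives $\rho\d_m\mathsf k=o(1)t^{-3/2}$ and $\rho^2\d_m^2\mathsf k=o(1)t^{-2}$. The last integral is therefore $o(1)Z^2$.

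For the remaining term, note that $\rho^2P_0=(D+2r)D+\si\rho\d_x\rho^{\si-1}\d_x$. Hence $|\rho^2P_0(t^\gamma\mathsf k)|\lesssim t^{\gamma'-3}$ everywhere. Where $\theta\le\theta_0$, Lemma~\ref{lem:euler}~(2) allows us to replace $r$ with $1/t$, up to small errors:
\[
 -\rho^2P_0(t^\gamma\mathsf k)\ge t^{\gamma-3}\Big(\big(\vartheta-\tfrac\gamma2\big)\gamma(1-\gamma)-C\theta-o(1)\Big).
\]
Fix $\theta_1\le\theta_0$ so that this is $\gtrsim t^{\gamma-3}$ outside $\mathcal A=\Omega\cap\{\theta\ge\theta_1\}$. We infer
\begin{equation}\label{eq:step1}
 Z\lesssim Z_P+Y,\qquad Y:=\big\|t^{(\gamma'-3)/2}\mathbf 1_{\mathcal A}\,\eta/\rho\big\|.
\end{equation}

\emph{Step 2: an elliptic test function.} Let
\[
 h=t^{\gamma'-3}\mathbf 1_{\mathcal A}\,\eta/\rho_0,\qquad\xi=\G(|\nabla T|^2h),\qquad\bar\xi=\G(|\nabla T|^2|h|).
\]
For $0<p<1$, \eqref{eq:barrier} with $\Psi=T^p$ gives $\G(|\nabla T|^2T^{p-2})\lesssim T^p$. Take $p=\gamma'/2$. By the Cauchy--Schwarz inequality, $\bar\xi^2\lesssim T^p\G(|\nabla T|^2T^{2-p}h^2)$. The measure $\rho_0\dd x\dd t$ is a multiple of $z^{1+\al}|\nabla T|^2\dd w\dd z$. The symmetry of the kernel, and the same bound with $1-p$ in place of $p$, thus yield
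\[
 \|t^{-(1+\gamma')/2}\bar\xi\|\lesssim\|t^{(3-\gamma')/2}h\|\lesssim Y .
\]
Let $\Xi=\sum_{|I|\le2}|\DD^I\xi|$, and let $c_1>0$ be small. At a point whose distance to $\mathcal A$ exceeds $c_1\ell^{1+\eps}$, differentiating the kernel gives $\Xi\lesssim\ell^{-2\eps}\bar\xi$. At the other points, $z\gtrsim\ell^{1+\eps}$ by Lemma~\ref{lem:euler}~(3). We cover them by balls of radius $\approx c_1\ell^{1+\eps}$, with bounded overlap, and use the interior $H^2$ estimate for $\Delta_\al$. On these balls, the weights vary by at most a factor $C\ell^{-C\eps}$. Altogether,
\begin{equation}\label{eq:Xi}
 \|t^{-(1+\gamma')/2}\xi\|+\|t^{-(1+\gamma')/2}\ell^{C\eps}\,\Xi\|\lesssim Y .
\end{equation}

\emph{Step 3: comparison of two bilinear forms.} Let $\eta^*=\rho_0\xi$. By \eqref{eq:lin-euler},
\[
 Y^2\approx\int\eta h\,\dd x\dd t=\int\Big(\frac{D_0\eta\,D_0\eta^*}{\rho_0}+\si\rho_0^{\si-1}\d_x\eta\,\d_x\eta^*\Big)\dd x\dd t,
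\]
while
\[
 -\int\eta^*P\eta\,\rho\,\dd x\dd t=\int\Big(\frac{D\eta\,D\eta^*}\rho+\si\rho^{\si-1}\d_x\eta\,\d_x\eta^*-\frac{\rho^3}4\d_m^2\eta\,\d_m^2\eta^*\Big)\dd x\dd t .
\]
The last left hand side is $\lesssim YZ_P$ in absolute value. Up to factors $\ell^{-C\eps}$, we have
\begin{gather*}
 |\rho/\rho_0-1|\lesssim\frac1{t\ell^2},\qquad|\ww-w|\lesssim\frac1{t\ell},\qquad\omega\lesssim\ell^2,\\
 |D\eta^*|+|D_0\eta^*|\lesssim\frac{\rho\,\Xi}t,\qquad|\d_x\eta^*|\lesssim\frac{\rho\,\Xi}{t\ell},\qquad\rho|\d_m^2\eta^*|\lesssim\frac\Xi{t^2\ell^2}.
\end{gather*}
So the two integrands differ by at most
\[
 \frac{C\ell^{-C\eps}}{(t\ell^2)^{1/2}}\,\frac{\rho\,\Xi}t\Big(\frac{|D\eta|}\rho+\frac{|\d_m\eta|}{\sqrt t}+\rho|\d_m^2\eta|\Big).
\]
The gain $t^{-\kappa/6}$ from \eqref{eq:gain} beats $\ell^{-C\eps}t^{(\gamma'-\gamma)/2}$. By \eqref{eq:Xi}, the integral of this quantity is $o(1)YZ$. Therefore $Y\lesssim Z_P+o(1)Z$, and we conclude by \eqref{eq:step1}.
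\end{proof}

Suppose $\|t^{1-\gamma/2}F\|<\infty$. By Proposition~\ref{prop:apriori}, the linear form
\[
 P\eta'\mapsto-\int F\,\d_m\eta'\,\rho\,\dd x\dd t,\qquad\eta'\in C_c^\infty(\{t>T_0\}),
\]
is bounded for the norm $\|t^{(\gamma+\kappa+1)/2}\rho\,\cdot\|$. The Riesz theorem gives $\eta$, depending linearly on $F$, such that
\begin{equation}\label{eq:dual}
 P\eta=\d_mF\ \text{ for }t>T_0,\qquad\|t^{-(\gamma+\kappa+1)/2}\eta/\rho\|\lesssim\|t^{1-\gamma/2}F\| .
\end{equation}

\subsection{A smooth correction}

We write ``$F=\O(t^k)$ in $L^p_tH$'' if
\[
 \Big(\frac1\tau\int_\tau^{2\tau}\|F(t)\|_H^p\,\dd t\Big)^{1/p}\lesssim\tau^{k+C\kappa},\quad\tau\ge T_0,
\]
with the usual modification for $p=\infty$. From now on, implicit constants are independent of $T_0$ and of the source term $g$, which is taken in
\[
 \mathcal K=\Big\{g:\ \Big(\frac1\tau\int_\tau^{2\tau}\|g(t)\|_{H_\Gamma}^\al\dd t\Big)^{1/\al}\le\tau^{-1.45}\text{ for all }\tau\ge T_0\Big\}.
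\]
Fix real $\chi_0,\chi_1,\chi_2\in C_c^\infty(\R)$, with $\chi_0=1$ on $[-2,2]$ and $\chi_{j+1}=1$ near the support of $\chi_j$. Let
\[
 \delta=10^{-3},\qquad\lambda=t^{1/2+\delta},\qquad R=(1-\lambda^{-2}\d_y^2)^{-1},\qquad\Pi=R^{25}.
\]

\begin{proposition}\label{prop:low}
There is a linear map $g\mapsto\zeta$ such that, for $g\in\mathcal K$, $\zeta$ is supported in a fixed compact set in $y$, and:
\begin{enumerate}
\item $\RE\zeta$ and $\d\zeta$ are $\O(t^{-0.425})$ in $L^\infty_tL^2(\varrho\,\dd y)$ and $\O(t^{-0.17})$ in $L^\infty_tL^\infty$. The same holds for $\d_0\zeta$, with $L^\al_t$ in place of $L^\infty_t$. Each further derivative $\d$, up to order $50$, costs a factor $t^{2\delta}$.
\item The error $h_0=V\mathcal L'\zeta-g$ is $\O(t^{-1.42})$ in $L^1_tH_\Gamma$, and $\Pi(\chi_1h_0)=\O(t^{-1.47})$ in $L^1_tL^2$.
\end{enumerate}
If $g_j\rightharpoonup g$ in $L^\al([T_0,\infty);L^2)$, with $g_j\in\mathcal K$, then $\zeta_j\to\zeta$ locally uniformly, together with the derivatives in $y$.
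\end{proposition}

No decay is claimed for $\IM\zeta$. This is why we write the correction as $Ve^\zeta$.

\begin{proof}
In this proof $H^k$ has the norm $\|(1-\d^2)^{k/2}f\|_{L^2}$, and $\|f\|_{H^k_\varrho}=\|\sqrt\varrho f\|_{H^k}$. By Proposition~\ref{prop:V}, commuting $\d$ or $\d_0$ with the weight produces coefficients of order $0$.

\smallbreak
\emph{Step 1: a rough solution.} Let $q_1$ solve $(\Sc+\omega)q_1=g$ and vanish at $t=\infty$. As $\omega$ is real, $q_1=\O(t^{-0.45})$ in $L^\infty_tL^2$. The function $f_1=q_1/V$ satisfies
\[
 \mathcal L'f_1=g/V-Wf_1-F,\qquad F:=-2\si\omega\RE f_1 .
\]
We have $\|t^{1-\gamma/2}F\|\lesssim1$, because $2-\gamma-2.9<-1$. Let $\eta$ be given by \eqref{eq:dual}, and $f_2=a+ib$ by \eqref{eq:ab}. We fix the additive constant in $b$ by $\int_{T_0}^{2T_0}\!\int b\chi_0^2\,\dd y\dd t=0$. Then
\begin{equation}\label{eq:rough}
 V\mathcal L'(f_1+f_2)-g=-Wq_1+i(\beta'-\beta)V\d_yf_2 .
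\end{equation}

By \eqref{eq:dual}, $\mathsf n=t^{-1/2}\sqrt\varrho\,\eta/\rho$ is $\O(t^{-7/16})$ in $L^2_tL^2$. In terms of $\mathsf n$, the equation $P\eta=\d_mF$ has the form
\[
 \d_0(\d_0\mathsf n+\mathcal B_1\mathsf n)=\mathcal B_4\mathsf n+\sqrt\varrho\,\d(tF),
\]
where $\mathcal B_j$ is a polynomial of degree $j$ in $\d$, with coefficients of order $0$. The right hand side is $\O(t^{-7/16})$ in $L^2_tH^{-4}$. The average of $\d_0\mathsf n+\mathcal B_1\mathsf n$ against a bump function on $[\tau,2\tau]$ satisfies the same bound, by integration by parts. Hence $\d_0\mathsf n=\O(t^{-7/16})$ in $L^2_tH^{-4}$. By \eqref{eq:ab}, $a$ and $\d b$ are $\O(t^{-7/16})$ in $L^2_tH^{-4}_\varrho$. The equation $\mathcal Lf_2=F$ then gives the same bound for $\d_0f_2$ in $L^2_tH^{-5}_\varrho$.

Since $\varrho\gtrsim1$ on compact sets, integration in time shows that $\int b\chi_0^2\,\dd y$ is bounded. By Poincar\'e's inequality, and since $\varrho\approx1$ on the support of $\chi_2'$, we get $\chi_2'b=\O(t^{1/16})$ in $L^2_tH^{-4}_\varrho$. Let $f=\chi_2(f_1+f_2)$. Using also the equation for $q_1$, we obtain
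\begin{equation}\label{eq:f}
 \RE f,\ \d f,\ \d_0f=\O(t^{-7/16})\quad\text{in }L^\al_tH^{-5}_\varrho .
\end{equation}
By the Sobolev embedding in time, $\RE f$ and $\d f$ are $\O(t^{-7/16})$ in $L^\infty_tH^{-6}_\varrho$.

\smallbreak
\emph{Step 2: regularization.} Let $J$ be the convolution in $y$ at the scale $t^{-1/2-2\delta}$, with a real $C_c^\infty$ kernel of integral one whose moments of order $1$ to $100$ vanish. Set $\zeta=Jf$. For $1\le j\le100$, both $1-J$ and $[\d_0,J]$ are of the form $(t^{-2\delta}\d)^jJ_j$, where $J_j$ is a convolution at the same scale with a bounded, compactly supported kernel. The weight $\varrho$ varies by a bounded factor at this scale. So $J$ maps $H^{-6}_\varrho$ to $H^j_\varrho$ with norm $\lesssim t^{2\delta(j+6)+C\kappa}$, and passing from $L^2(\varrho\,\dd y)$ to $L^\infty$ costs $t^{1/4+\delta}$. As $-7/16+12\delta<-0.425$, this proves (1) and the first bound in (2).

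On the support of $\chi_1$, $h_0$ is the sum of \eqref{eq:rough} and $V\mathcal L'(J-1)f$. The former is $\O(t^{-1.9})$ in $L^1_tH^{-5}$. The operator $t\mathcal L'$ involves only $\d_0$, $\d$, $\d^2$ and $\RE$. So by \eqref{eq:f}, the latter is $\O(t^{-1-7/16-86\delta})$ in $L^1_tH^{-50}$. Since $\Pi$ maps $H^{-50}$ to $L^2$ with norm $t^{50\delta}$, and $7/16+36\delta>0.47$, the second bound in (2) follows.

Finally, all the steps are linear and bounded, so $g_j\rightharpoonup g$ implies $\zeta_j\to\zeta$ as distributions. The bound on $\d_0\zeta_j$ in $L^\al_t$, $\al>1$, and Ascoli's theorem give the last claim.
\end{proof}

\section{The linearized equation: high frequencies}\label{sec:high}

Let $g\in\mathcal K$, let $\zeta$ be as above, and $\tilde V=Ve^\zeta$. The linearization of \eqref{eq:v} at $\tilde V$ is $q\mapsto\Sc q+\mathsf Aq+\mathsf B\bar q$, where
\[
 \mathsf A=(1+\si)t^{-\si}|\tilde V|^{2\si},\qquad\mathsf B=\si t^{-\si}|\tilde V|^{2\si-2}\tilde V^2 .
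\]
We remove its unstable part, by setting
\[
 K=\chi_0\mathsf B,\qquad L^\sharp q=\Sc q+\mathsf Aq+\mathsf B\bar q-\Pi(K\bar q).
\]
For $1\le j\le50$, Proposition~\ref{prop:low} gives $\lambda^{-j}|\d_y^j\zeta|\lesssim t^{-0.1}$. With Proposition~\ref{prop:V}, we infer
\begin{equation}\label{eq:coeff}
\begin{gathered}
 \<y\>(|\mathsf A|+|\mathsf B|)\lesssim t^{-1+C\kappa},\qquad\lambda^{-j}(|\d_y^j\mathsf A|+|\d_y^j\mathsf B|)\lesssim t^{-1-\delta+C\kappa},\\
 |(1-\chi_0)\mathsf B|\lesssim t^{-\si},\qquad\d_t\mathsf B=\O(t^{-2})\text{ in }L^1_tL^\infty .
\end{gathered}
\end{equation}
For a function $M$, we have $\Pi M\Pi^{-1}-M=\Pi[M,\Pi^{-1}]$, and the Leibniz rule gives
\begin{equation}\label{eq:comm}
 \|\Pi M\Pi^{-1}-M\|_{L^2\to L^2}\lesssim\max_{1\le j\le50}\lambda^{-j}\|\d_y^jM\|_{L^\infty}.
\end{equation}
In particular, $h=-e^\zeta h_0$ satisfies the same two bounds as $h_0$.

\begin{proposition}\label{prop:high}
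The equation $L^\sharp q=h$ has a unique solution $q\in C([T_0,\infty);L^2)$ tending to zero at infinity. It is continuous with values in $H_\Gamma$, and
\begin{gather*}
 q=\O(t^{-0.42})\text{ in }L^\infty_tH_\Gamma,\qquad q=\O(t^{-0.17})\text{ in }L^4_tL^\infty,\\
 \Pi(K\bar q)=\O(t^{-1.47})\text{ in }L^\infty_tH_\Gamma .
\end{gather*}
\end{proposition}

\begin{proof}
\emph{Step 1: an $L^2$ estimate.} Suppose that $q\in C_tL^2$ tends to zero at infinity, and
\begin{equation}\label{eq:general}
 L^\sharp q=\frac{ic_0}t(1-R)q+h_1+h_2,\qquad c_0\ge0,\quad\|h_2(t)\|_{L^2}\lesssim t^{-1-\delta/2}\|q(t)\|_{L^2}.
\end{equation}
We claim that
\begin{equation}\label{eq:L2}
 \|q(t)\|_{L^2}\lesssim\int_t^\infty\|h_1(t')\|_{L^2}\dd t' .
\end{equation}
Let $N=\lambda^{-2}(R+\dots+R^{25})$, so that $\d_y^2N=\Pi-1$, and set $\tilde q=q-t^2N(K\bar q)$. The operator $t^2NK$ has norm $\lesssim t^{-2\delta+C\kappa}$, so $\|\tilde q\|_{L^2}\approx\|q\|_{L^2}$. Using $i\d_t\bar q=\d_y^2\bar q/(2t^2)-\overline{\Sc q}$, we compute
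\begin{align*}
 \Sc\tilde q&=\Sc q+(1-\Pi)(K\bar q)+N\Big(\d_y(\bar q\,\d_yK)-\frac12\bar q\,\d_y^2K\Big)\\
 &\quad+t^2N\big(K\overline{\Sc q}\big)-i\big(\d_t(t^2NK)\big)\bar q .
\end{align*}
The second term cancels the corresponding term in the equation for $\Sc q$. By \eqref{eq:coeff},
\[
 \Big\|\Sc\tilde q+\mathsf A\tilde q-\frac{ic_0}t(1-R)\tilde q\Big\|_{L^2}\lesssim\|h_1\|_{L^2}+\big(t^{-\si}+\epsilon(t)\big)\|\tilde q\|_{L^2},
\]
where $\epsilon=\O(t^{-1-\delta/2})$ in $L^1_t$. As $\mathsf A$ is real and $1-R\ge0$,
\[
 \frac{\dd}{\dd t}\|\tilde q\|_{L^2}\ge-C\|h_1\|_{L^2}-C\big(t^{-\si}+\epsilon(t)\big)\|\tilde q\|_{L^2}.
\]
Since $\si>1$, integrating backward proves \eqref{eq:L2}. The proof is unchanged if $\mathsf B$ is replaced with $-\mathsf B$.

\smallbreak
\emph{Step 2: existence.} Uniqueness follows from \eqref{eq:L2}. For existence, solve the equation with zero data at a large time. We have
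\[
 \Gamma(\mathsf B\bar q)=-\mathsf B\,\overline{\Gamma q}+(2y\mathsf B-it^{-1}\d_y\mathsf B)\bar q,\qquad[\Gamma,\mathsf A]=-it^{-1}\d_y\mathsf A,
\]
and $[\Gamma,\Pi]$ is bounded. So $\Gamma q$ solves the equation with $-\mathsf B$ in place of $\mathsf B$, and with a source bounded in $L^2$ by $\|\Gamma h\|_{L^2}+Ct^{-1+C\kappa}\|q\|_{L^2}$. Applying \eqref{eq:L2} twice, and letting the final time go to infinity, we obtain $q$ and its $H_\Gamma$ bound. The $L^4_tL^\infty_x$ Strichartz estimate \cite{Caz} reads, in the present variables and on $[\tau,2\tau]$,
\[
 \|q\|_{L^4L^\infty}\lesssim\tau^{1/2}\big(\|q\|_{L^\infty L^2}+\|\Sc q\|_{L^1L^2}\big).
\]
This gives the second bound.

\smallbreak
\emph{Step 3: the removed term.} We have
\[
 L^\sharp(\chi_1q)=\chi_1h+\frac1{t^2}\Big(\d_y(\chi_1'q)-\frac12\chi_1''q\Big)-(1-\chi_1)\Pi(K\bar q).
\]
The last term is $\O(t^{-10})$ in $L^\infty_tL^2$, because the kernel of $\Pi$ decays exponentially at the scale $1/\lambda$. Now apply $\Pi$, and note that $t\d_t\Pi=50(1/2+\delta)(1-R)\Pi$. By \eqref{eq:coeff} and \eqref{eq:comm}, $\Pi(\chi_1q)$ solves an equation of the form \eqref{eq:general}, with
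\[
 \|h_1\|_{L^2}\lesssim\|\Pi(\chi_1h)\|_{L^2}+t^{-2}\lambda\|q\|_{L^2}.
\]
Hence $\Pi(\chi_1q)=\O(t^{-0.47})$ in $L^\infty_tL^2$. As $K=K\chi_1$, \eqref{eq:comm} gives the announced bound for $\Pi(K\bar q)$ in $L^2$. The same argument applies to $\Pi(yK\bar q)$. Since $[y,\Pi]$ and $t^{-1}\d_y\Pi$ have norms $\lesssim t^{-1/2+\delta}$, the bound holds in $H_\Gamma$.
\end{proof}

\section{Conclusion}\label{sec:end}

\subsection{Proof of Theorem~\ref{theo:main}}

For $g\in\mathcal K$, let $\zeta$ and $q$ be given by Propositions~\ref{prop:low} and \ref{prop:high}. Set $v=\tilde V+q$ and
\[
 \mathcal N=t^{-\si}\big(|v|^{2\si}v-|\tilde V|^{2\si}\tilde V\big)-\mathsf Aq-\mathsf B\bar q .
\]
By \eqref{eq:exp} and the equation $L^\sharp q=-e^\zeta(V\mathcal L'\zeta-g)$,
\[
 \Sc v+t^{-\si}|v|^{2\si}v=e^\zeta\big(g-\Phi(g)\big),
\]
where
\[
 \Phi(g)=-VW-VQ(\zeta)-e^{-\zeta}\big(\Pi(K\bar q)+\mathcal N\big).
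\]
We estimate $\Phi(g)$ in $L^\al_tH_\Gamma$. Multiplication by $e^{-\zeta}$ is bounded on $H_\Gamma$, and $|\Gamma\tilde V|\lesssim\<y\>|V|$. By Propositions~\ref{prop:V}, \ref{prop:low} and \ref{prop:high},
\[
 VW=\O(t^{-1.5}),\qquad VQ(\zeta)=\O(t^{-1.59}),\qquad\Pi(K\bar q)=\O(t^{-1.47}).
\]
The operator $\Gamma$ acts like a derivative on gauge invariant expressions, and $2\si>2$. Taylor's formula and \eqref{eq:coeff} therefore give
\[
 \|\mathcal N\|_{H_\Gamma}\lesssim t^{-1+C\kappa}\big(\|q\|_{L^\infty}+\|q\|_{L^\infty}^{2\si}\big)\|q\|_{H_\Gamma}.
\]
Since $2\si\al=4$, we get $\mathcal N=\O(t^{-1.59})$ in $L^\al_tH_\Gamma$. Thus $\Phi(g)=\O(t^{-1.47})$. For $\kappa_0$ small and $T_0$ large, $\Phi$ maps $\mathcal K$ into itself.

The set $\mathcal K$ is convex, and it is compact and metrizable for the weak topology of $L^\al([T_0,\infty);L^2)$. Let $g_j\rightharpoonup g$ in $\mathcal K$. Then $\zeta_j\to\zeta$ as in Proposition~\ref{prop:low}. The functions $q_j$ are locally bounded in $L^\infty_tH^1_y$, and $\d_tq_j$ is locally bounded in $L^\al_tH^{-1}_y$. So $(q_j)$ is relatively compact for locally uniform convergence. Any limit point solves $L^\sharp q=h$ and decays in $L^2$, hence equals $q$. It follows that $\Phi(g_j)\to\Phi(g)$ as distributions, and therefore weakly. By the Schauder--Tychonoff theorem, $\Phi$ has a fixed point.

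For this $g$, $v$ solves \eqref{eq:v}. The corresponding $u\in C([T_0,\infty);H^1)$ solves \eqref{eq:NLS}, and extends to all times. Since $\RE\zeta\to0$ uniformly and $q\to0$ in $L^2$, we have $\||v(t)|^2-\varrho(t)\|_{L^1}\to0$, and \eqref{eq:main} follows from Proposition~\ref{prop:V}. Finally,
\[
 \|u(t)\|_{L^\infty}\lesssim\|\omega(t)\|_{L^\infty}^{1/(2\si)}+t^{-1/2}\|q(t)\|_{L^\infty},
\]
where $\omega\lesssim z^2\lesssim t^{-1+\kappa/2}$. By the Sobolev embedding in $x$, $t^{-1/2}\|q\|_{L^\infty}\lesssim\|q\|_{H_\Gamma}$, so $\|u(t)\|_{L^\infty}\to0$. The $L^4_tL^\infty$ bound on $q$ gives \eqref{eq:decay}.\qed

\subsection{Proof of Corollary~\ref{cor:main}}

Suppose that such a decomposition exists, and let $\varrho_+\in L^1$ be the limit of $t|u_{\rm rad}(t,ty)|^2$. Choose $J$ such that $\limsup\|\sum_{j>J}u_j\|_{L^2}\le1/4$. The measure $\nu_s$ has no atom and is carried by a Lebesgue null set. So there is a continuous $\chi:\R\to[0,1]$, vanishing near $v_1,\dots,v_J$, with $\int\chi^2\dd\nu_s\ge1/2$ and $\int\chi^2\varrho_+\le1/16$. The decomposition implies
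\[
 \limsup_{t\to\infty}\|\chi(x/t)u(t)\|_{L^2}\le\frac12,
\]
whereas by \eqref{eq:main} the limit is at least $1/\sqrt2$. This is a contradiction.\qed

\begin{thebibliography}{99}

\bibitem{BLaM} D.~Bilman, T.~Laurens, and P.~D. Miller. Spectral characterization of rogue waves of infinite order. arXiv:2612.35928.

\bibitem{BLM} D.~Bilman, L.~Ling, and P.~D. Miller. Extreme superposition: rogue waves of infinite order and the Painlev\'e-III hierarchy. \emph{Duke Math. J.}, 169, 2020.

\bibitem{BM} D.~Bilman and P.~D. Miller. General rogue waves of infinite order: exact properties, asymptotic behavior, and effective numerical computation. arXiv:2408.05390.

\bibitem{BJM} M.~Borghese, R.~Jenkins, and K.~D. T.-R. McLaughlin. Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 35, 2018.

\bibitem{BuJM} R.~J. Buckingham, R.~M. Jenkins, and P.~D. Miller. Suleimanov--Talanov self-focusing and the hierarchy of the focusing nonlinear Schr\"odinger equation. arXiv:2507.01393.

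\bibitem{BGTV} N.~Burq, V.~Georgiev, N.~Tzvetkov, and N.~Visciglia. $H^1$ scattering for mass-subcritical NLS with short-range nonlinearity and initial data in $\Sigma$. arXiv:2111.07802.

\bibitem{CCF} R.~Carles, Q.~Chauleur, and G.~Ferriere. On the dependence of the nonlinear Schr\"odinger flow upon the power of the nonlinearity. arXiv preprint, 2025.

\bibitem{Caz} T.~Cazenave. \emph{Semilinear Schr\"odinger equations}. Courant Lecture Notes in Mathematics 10, 2003.

\bibitem{CF} R.~Courant and K.~O. Friedrichs. \emph{Supersonic flow and shock waves}. Interscience, 1948.

\bibitem{CM} S.~Cuccagna and M.~Maeda. The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$. arXiv:2404.14287.

\bibitem{Fri} K.~O. Friedrichs. Symmetric positive linear differential equations. \emph{Comm. Pure Appl. Math.}, 11, 1958.

\bibitem{Ger} P.~G\'erard. Remarques sur l'analyse semi-classique de l'\'equation de Schr\"odinger non lin\'eaire. \emph{S\'eminaire \'Equations aux D\'eriv\'ees Partielles}, \'Ecole Polytechnique, 1992--1993.

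\bibitem{Jia} Q.~Jia. Scattering for the focusing $H^{1/2}$-critical nonlinear Schr\"odinger equation with large data. arXiv:2608.20072.

\bibitem{Sha} J.~Shatah. Normal forms and quadratic nonlinear Klein--Gordon equations. \emph{Comm. Pure Appl. Math.}, 38, 1985.

\bibitem{Sof} A.~Soffer. Existence of nontrivial weakly localized asymptotic states for focusing NLS. arXiv:2612.38164.

\bibitem{Tal} V.~I. Talanov. Self focusing of wave beams in nonlinear media. \emph{JETP Lett.}, 2, 1965.

\bibitem{Tao07} T.~Tao. A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations. \emph{Dyn. Partial Differ. Equ.}, 4, 2007.

\bibitem{Tao09} T.~Tao. Why are solitons stable? \emph{Bull. Amer. Math. Soc.}, 46, 2009.

\bibitem{TY} Y.~Tsutsumi and K.~Yajima. The asymptotic behavior of nonlinear Schr\"odinger equations. \emph{Bull. Amer. Math. Soc.}, 11, 1984.

\bibitem{Wei} A.~Weinstein. Generalized axially symmetric potential theory. \emph{Bull. Amer. Math. Soc.}, 59, 1953.

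\end{thebibliography}
\end{document}
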